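\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Multiplier ideals from iterated Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula for the multiplier ideals of an arbitrary ideal $I$ in a complex polynomial ring. Up to integral closure, they are products of powers of $I$ with a single fractional ideal, which is written down from the generators of $I$ by taking Jacobian determinants. No resolution of singularities appears in the formula, and for monomial ideals it is Howald's theorem. We deduce that log canonical thresholds of ideals with a bounded number of terms are given by finitely many rational functions of the exponents. Over the reals we obtain uniform sublevel set estimates for polynomials that are sharp up to logarithms in every dimension.
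\end{abstract}

\maketitle

\section{Introduction}

A log resolution determines the multiplier ideals of an ideal, but one can rarely be written down. So formulas have been found one class at a time. They are known for monomial ideals (Howald~\cite{Howald}, Blickle~\cite{Blickle}), for hyperplane arrangements (Musta\c{t}\u{a}~\cite{Mustata}, Teitler~\cite{Teitler}) and for monomial space curves (Thompson~\cite{Thompson,Thompson2}). For binomial ideals, see Shibuta \& Takagi~\cite{ST}, Blanco \& Encinas~\cite{BE} and the recent paper of Shibuta~\cite{Shibuta2}. For a general ideal there are algorithms, which run a resolution procedure or compute with $D$-modules~\cite{BL,Shibuta1}. Here we give one formula for all ideals. We start from the definition.

\begin{defn}
Let $I$ be a nonzero ideal of $R=\C[x_1,\ldots,x_n]$ and let $\pi:X\to\A^n$ be a log resolution with $I\O_X=\O_X(-F)$. For rational $\lambda>0$, the \emph{multiplier ideal} $\J(I^\lambda)\subseteq R$ consists of the sections of $\O_X(K_{X/\A^n}-\lfloor\lambda F\rfloor)$.
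\end{defn}

Throughout, $\nu$ denotes a divisorial valuation that is nonnegative on $R$. Its log discrepancy $A(\nu)$ is one more than the coefficient of its divisor in the relative canonical divisor. Following Lipman~\cite{Lipman}, the definition can be restated as
\begin{equation}\label{Lipman}
 \J(I^\lambda)=\bigcap_\nu\{h\in R\mid \nu(h)>\lambda\nu(I)-A(\nu)\}.
\end{equation}
As Thompson~\cite[Section~2]{Thompson} explains, the problem is to find finitely many $\nu$ that suffice and to find the corresponding numbers. We will obtain both from one explicit fractional ideal.

Fix nonzero generators $f_1,\ldots,f_r$ of $I$ and write
\[
 [g_1,\ldots,g_n]=\det(\partial g_j/\partial x_l).
\]
The \emph{iterated Jacobians} are the expressions built from $x_1,\ldots,x_n,f_1,\ldots,f_r$ with this bracket. Each $x_j$ and $f_j$ has \emph{length} $1$, and the length of $[g_1,\ldots,g_n]$ is one more than the sum of the lengths of the $g_j$. Let $G_N$ be the finite set of iterated Jacobians of length at most $N$. Call $N$ \emph{admissible} if one of the following holds.
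\begin{itemize}
 \item[(a)] Each $f_j$ has degree at most $d$, where $d\geq1$, and $N\geq(nd)^{(n+1)^n}$.
 \item[(b)] Each $f_j$ has at most $k$ terms and $N\geq2^{(4q)^{n+1}}$, where $q=n!\,k+n+1$.
\end{itemize}
Define the fractional ideal
\[
 \jj_N=\left(\frac{[g_1,\ldots,g_n]}{g_1\cdots g_n}\ \middle|\ g_1,\ldots,g_n\in G_N\text{ nonzero}\right).
\]
For a nonzero fractional ideal $\jj$ and positive integers $a,b$, we write $h\in\overline{\jj I^{a/b}}$ if $h^b$ is integral over $\jj^bI^a$. Equivalently, $\nu(h)\geq\nu(\jj)+\frac ab\nu(I)$ for all $\nu$. Let $V(\jj)$ be the finite set of $\nu$ with $\nu(I)>0$ whose divisors lie on the normalized blowup of $\jj I$.

\begin{main}
Let $N$ be admissible and let $\jj=\jj_N$. For every $\lambda$ and all sufficiently small rational $\eps>0$,
\[
 \J(I^\lambda)=R\cap\overline{\jj\,I^{\lambda+\eps}}
 =\bigcap_{\nu\in V(\jj)}\{h\in R\mid\nu(h)>\lambda\nu(I)+\nu(\jj)\}.
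\]
\end{main}

Nothing is assumed about the singularities of $I$. In case (b), the bound depends on neither the degrees nor the number of the generators. The bounds are very large, and we do not claim an efficient algorithm. The point is that the same differential expressions work for every choice of coefficients, and in case (b) for every choice of exponents. We draw three consequences.
\begin{itemize}
 \item Every divisorial valuation that computes a jumping number is monomial in $n$ iterated Jacobians (Corollary~\ref{adapted}).
 \item For a fixed total number of terms, the log canonical threshold is one of finitely many rational functions of the exponents, however degenerate the coefficients are (Theorem~\ref{few}).
 \item For a real polynomial, the generators of $\jj_N$ determine the volumes of the sublevel sets up to logarithms and doubling, with constants depending only on $n$ and the degree (Theorem~\ref{real}).
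\end{itemize}

The ingredients have a history. Thompson's proof rests on the toric resolutions of Gonz\'alez~P\'erez and Teissier~\cite{GPT}. Teissier asked whether every singularity can be resolved torically after adjoining functions to the coordinates. Such functions exist by work of Luxton \& Qu~\cite{LQ} and Tevelev~\cite{Tevelev}, but they are extracted from a resolution that is already given. The relation between log discrepancies and logarithmic forms is studied by Temkin~\cite{Temkin}. Jacobians are iterated, together with radicals, in Kohn's algorithm for subelliptic multipliers~\cite{Kohn}. Our iterated Jacobians are exactly the operators that Gressman~\cite{Gressman} used to bound sublevel sets from above, after Carbery, Christ \& Wright~\cite{CCW} and Phong, Stein \& Sturm~\cite{PSS}. The new direction here is the converse: finitely many of these operators always give the exact answer. Its proof uses the classical device of maximal contact, in which a function of order $m$ is differentiated $m-1$ times. The explicit local resolutions of Greenblatt~\cite{Greenblatt} and of Collins, Greenleaf \& Pramanik~\cite{CGP} give other approaches to the real integrability index.

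Section~2 contains the easy inclusion, Howald's theorem, and an example showing why iteration is needed. We prove the Main Theorem in Section~3. The last two sections treat ideals with few terms and real polynomials.

\section{On logarithmic Jacobians and multiplier ideals}

Call $[g_1,\ldots,g_n]/(g_1\cdots g_n)$ a \emph{logarithmic Jacobian}. It is the coefficient of $dx_1\wedge\cdots\wedge dx_n$ in $d\log g_1\wedge\cdots\wedge d\log g_n$. We say that $\nu$ is \emph{monomial in} $g_1,\ldots,g_n$ if the value of every polynomial in the $g_j$ with complex coefficients is the least value of its terms. The first lemma is standard.

\begin{lem}\label{logpole}
For nonzero $g_1,\ldots,g_n\in R$, the logarithmic Jacobian has value at least $-A(\nu)$. If equality holds, then $\nu$ is monomial in $g_1,\ldots,g_n$.
\end{lem}
\begin{proof}
Let $t$ be a uniformizer of the valuation ring and let $y_2,\ldots,y_n$ lift a transcendence basis of its residue field $\kappa$. Put $\omega=d\log t\wedge dy_2\wedge\cdots\wedge dy_n$. Then $dx_1\wedge\cdots\wedge dx_n$ is a unit times $t^{A(\nu)}\omega$. Writing $g_j=t^{m_j}u_j$ with $u_j$ a unit, we see that $d\log g_1\wedge\cdots\wedge d\log g_n=\delta\omega$ with $\nu(\delta)\geq0$. This is the inequality. The residue of $\delta$ is the same coefficient formed from the initial forms $t^{m_j}\bar u_j\in\kappa(t)$. If it is nonzero, the initial forms are algebraically independent over $\C$, so terms of least value cannot cancel.
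\end{proof}

\begin{lem}\label{easy}
Let $\jj\supseteq R$ be generated by finitely many logarithmic Jacobians. For all sufficiently small $\eps>0$, the following conditions on $h\in R$ are equivalent.
\begin{itemize}
 \item[(1)] $h\in\overline{\jj I^{\lambda+\eps}}$.
 \item[(2)] $\nu(h)>\lambda\nu(I)+\nu(\jj)$ for all $\nu$ with $\nu(I)>0$.
 \item[(3)] $\nu(h)>\lambda\nu(I)+\nu(\jj)$ for all $\nu\in V(\jj)$.
\end{itemize}
They imply $h\in\J(I^\lambda)$. The converse holds if $\nu(\jj)=-A(\nu)$ for all $\nu\in V(\jj)$.
\end{lem}
\begin{proof}
Clearly (1) implies (2) and (2) implies (3). Since $V(\jj)$ is finite and the values are integers, (3) gives $\nu(h)\geq(\lambda+\eps)\nu(I)+\nu(\jj)$ on $V(\jj)$ for small $\eps$ independent of $h$. This also holds for the other prime divisors of the normalized blowup, where $\nu(I)=0$ and $\nu(\jj)\leq0$. Both $\jj$ and $I$ become invertible on that blowup. So these inequalities say that a $\Q$-Cartier divisor is effective, and they then hold for every $\nu$. This is (1). The last two statements follow from Lemma~\ref{logpole} and \eqref{Lipman}.
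\end{proof}

\begin{ex}[Howald's theorem]
Suppose the $f_j$ are monomials. Then every iterated Jacobian is a constant times a monomial. The logarithmic Jacobian of $n$ monomials is the determinant of their exponent vectors divided by $x_1\cdots x_n$. So $\jj_N=(x_1\cdots x_n)^{-1}R$, and the Main Theorem says that $h\in\J(I^\lambda)$ exactly when $x_1\cdots x_nh\in\overline{I^{\lambda+\eps}}$. This is the theorem of~\cite{Howald}.
\end{ex}

\begin{ex}
Let $I=(f)\subseteq\C[x,y]$, where $f=u^2-x^5$ and $u=y-x^2$. Here $[x,f]=2u$ and $[y,f]=4xu+5x^4$. Take the valuation that is monomial in $x,u$ with weights $1,3$. It gives $f$ the value $5$, and it gives the value $-3$ to every nonzero logarithmic Jacobian formed from $x,y,f$. So these forms cannot show that $1\in\J(I^\lambda)$ for any $\lambda\geq3/5$.

Now use the iterated Jacobians $x$, $2u$ and $f$. Their logarithmic Jacobians generate $\jj=(xuf)^{-1}(u^2,x^5)$. The set $V(\jj)$ consists of $\ord_f$ and the valuation $\nu$ that is monomial in $x,u$ with weights $2,5$. Their values on $\jj$ are $-1$ and $-7$, the negatives of their log discrepancies. By Lemma~\ref{easy},
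\[
 \J(I^\lambda)=\{h\mid\ord_f(h)>\lambda-1\text{ and }\nu(h)>10\lambda-7\}.
\]
The threshold is $7/10$. As happens here, the last sentence of Lemma~\ref{easy} can certify a much smaller set than $G_N$.
\end{ex}

To prove the other inclusion, we will replace a given $\nu$ by a valuation $w\leq\nu$ with $w(I)=\nu(I)$ and apply the next lemma to $w$. The lemma is a form of the change of variables computation behind the arc space description of multiplier ideals~\cite{ELM}.

\begin{lem}\label{change}
Let $w$ be a real valuation, nonnegative on $R$, of a field containing $R$. Let $D_1,\ldots,D_n$ be $\C$-derivations of this field such that $w(D_j\phi)\geq w(\phi)$ for all $\phi$. If $w(I)>0$ and $h\in\J(I^\lambda)$, then
\[
 w(h)+w(\det(D_jx_l))>\lambda w(I).
\]
\end{lem}
\begin{proof}
Choose \'etale coordinates $y_1,\ldots,y_n$ at the center of $w$ on a log resolution, so that $y_1,\ldots,y_b$ cut out the components of $F+K_{X/\A^n}$ through the center. Let $m_j$, $k_j$ and $h_j$ be the orders of $I$, $K_{X/\A^n}$ and $h$ along $y_j=0$. Then $h_j+k_j+1>\lambda m_j$ and $w(y_j)>0$ for $j\leq b$. Also $b\geq1$, since $w(I)=\sum m_jw(y_j)>0$. The chain rule gives $w(\det(D_jx_l))\geq\sum(k_j+1)w(y_j)$, and $w(h)\geq\sum h_jw(y_j)$. Add these two inequalities.
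\end{proof}

\section{The formula for an arbitrary ideal}

We will regard $\nu$ as a point $p$ over a valued field and construct a polydisc around $p$ on which no $f_j$ changes its size. We start with a coordinate polydisc and shrink it repeatedly, each time by imposing a bound on an iterated Jacobian. This rule lets us read the volume of the final polydisc from a logarithmic Jacobian. The construction proceeds one variable at a time.

Let $\kappa$ be a field of characteristic zero and let $K=\bigcup_e\kappa((t^{1/e}))$. Let $v$ be the order in $t$, with valuation ring $\O$ and maximal ideal $\mm$. By a power series over $K$ or $\O$ we always mean one whose coefficients lie in a single $\kappa((t^{1/e}))$. Thus $\O[[z]]=\bigcup_e\kappa[[t^{1/e},z]]$, and the inverse function theorem and Weierstrass preparation are available.

Until the end of the proof of Theorem~\ref{box}, we allow $f_1,\ldots,f_r\in K[x_1,\ldots,x_n]$. Iterated Jacobians and admissible $N$ are defined as before. Fix $p\in K^n$ with all $p_j\neq0$ and all $f_j(p)\neq0$. For $0\leq i\leq n$, let
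\[
 P_i=K[[x_1-p_1,\ldots,x_i-p_i]].
\]
We map polynomials to $P_i$ by setting $x_j=p_j$ for $j>i$. The constant term of $\phi\in P_i$ is written $\phi(p)$.

\begin{defn}
A \emph{box} in $P_i$ is a subring $B=\O[[z_1,\ldots,z_i]]$ containing $x_1/p_1,\ldots,x_i/p_i$, where $z_1,\ldots,z_i$ generate the maximal ideal of $P_i$. Any such $z_1,\ldots,z_i$ is a \emph{coordinate system} for $B$. The \emph{initial box} has coordinates $t^{-v(p_j)}(x_j-p_j)$.
\end{defn}

A box is a ring of bounded functions on an open polydisc, so a larger ring corresponds to a smaller polydisc. Elements $z_1',\ldots,z_i'$ of $B$ that vanish at $p$ form a coordinate system exactly when $\det(\partial z'/\partial z)(p)$ is a unit of $\O$.

For nonzero $\phi\in B[1/t]$, let $w_B(\phi)$ be the largest $c$ with $t^{-c}\phi\in B$. The \emph{reduction} of $\phi$ is the image of $t^{-w_B(\phi)}\phi$ in $B/\mm B=\kappa[[z]]$. The function $w_B$ is a valuation, and for boxes $B\subseteq B'$ we have
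\begin{equation}\label{mono}
 w_B(\phi)\leq w_{B'}(\phi)\leq v(\phi(p)).
\end{equation}
Call a polynomial $g$ a \emph{parameter} on $B$ if it is nonzero in $P_i$ and its reduction has a nonzero linear part. In that case $z_g=t^{-w_B(g)}(g-g(p))$ can replace a suitable member of any coordinate system.

\begin{defn}
Let $g$ be a parameter on $B$, let $z_g,z_2,\ldots,z_i$ be a coordinate system, and let $\delta$ be a rational number with
\begin{equation}\label{depth}
 0\leq\delta\leq v(g(p))-w_B(g).
\end{equation}
The \emph{cut} of $B$ by $g$ with depth $\delta$ is the box $\O[[t^{-\delta}z_g,z_2,\ldots,z_i]]$. If $S$ is a set of polynomials containing the $x_j$, an \emph{$S$-box} is a box obtained from the initial box by finitely many cuts by elements of $S$.
\end{defn}

The determinant criterion shows that a cut does not depend on the choice of $z_2,\ldots,z_i$.

\begin{lem}\label{coords}
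Let $B\subseteq P_i$ be an $S$-box.
\begin{itemize}
 \item[(1)] There are parameters $g_1,\ldots,g_i\in S$ such that $z_{g_1},\ldots,z_{g_i}$ is a coordinate system.
 \item[(2)] There is $a(B)\in\Q$ such that, in every coordinate system, $\det(\partial x_l/\partial z_j)_{j,l\leq i}$ is $t^{a(B)}$ times a unit of $B$.
\end{itemize}
\end{lem}
\begin{proof}
Both statements hold for the initial box. Before cutting a box $B$ by $g$, exchange one of the $g_j$ for $g$. On the cut,
\[
 g=g(p)+t^{w_B(g)+\delta}\,(t^{-\delta}z_g).
\]
By \eqref{depth}, $g$ is still a parameter, and its new coordinate is $t^{-\delta}z_g$. The other $g_j$ are unaffected. This proves (1). The determinant in (2) is multiplied by a unit under a change of coordinates and by $t^\delta$ under a cut.
\end{proof}

We need to bound how often a function has to be differentiated. Put $\beta(L)=(dL)^n$ in case (a) and $\beta(L)=(8^qL)^{4q-4}$ in case (b). For the second case we use the following form of Khovanskii's theorem.

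\begin{thm}[{\cite[\S1.4]{Khovanskii}}]\label{Kh}
Consider $m$ equations in $\zeta\in\R^m$, each a real polynomial of degree at most $D$ in the functions $e^{\langle a_l,\zeta\rangle}$, $\sin\langle b_l,\zeta\rangle$ and $\cos\langle b_l,\zeta\rangle$, for $1\leq l\leq q$. The number of nondegenerate solutions with all $|\langle b_l,\zeta\rangle|<\pi/2$ is at most $D^m(mD+q+1)^{2q}\,2^{2q^2}$.
\end{thm}

\begin{lem}\label{order}
Let $g_1,\ldots,g_i,h$ be iterated Jacobians of length at most $L$ that together involve at most $n!$ of the generators. Suppose a box $B\subseteq P_i$ has coordinates $z_j=t^{-c_j}(g_j-g_j(p))$, and $h\neq0$ in $P_i$. Then the reduction of $h$ has order at most $\beta(L)$.
\end{lem}
\begin{proof}
Let $m\geq1$ be the order and let $H=t^{-w_B(h)}h$. Choose $\theta\in\kappa^i$ with $\theta_i=1$ at which the lowest form of the reduction does not vanish. The one variable series $H(\theta\sigma)\in\O[[\sigma]]$ has Weierstrass degree $m$. Its derivative has finitely many roots of positive value in the algebraic closure $\overline K$. So, for some $c\in\mm$, the equation $H(\theta\sigma)=c$ has $m$ simple roots of positive value. Evaluating $x_1,\ldots,x_i$ at $z=\theta\sigma$ for these roots gives solutions in $\overline K^{\,i}$ of the polynomial system
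\[
 z_1=\theta_1z_i,\quad\ldots,\quad z_{i-1}=\theta_{i-1}z_i,\quad H=c.
\]
These $m$ solutions are distinct because $z_i=\sigma$ on them, and they are nondegenerate by the chain rule. They satisfy $v(x_j/p_j-1)>0$.

In case (a) the equations have degree at most $dL$, and B\'ezout's theorem gives $m\leq(dL)^n$.

In case (b), take the monomials of the generators involved, together with $x_1,\ldots,x_n$ and $(x_1\cdots x_n)^{-1}$. There are at most $q$ of them. Since
\[
 [\phi_1,\ldots,\phi_n]=(x_1\cdots x_n)^{-1}\det(x_l\,\partial\phi_j/\partial x_l),
\]
our equations are polynomials of degree at most $L$ in these monomials. Rescale the variables by $p$. We have shown that some system of this shape has $m$ nondegenerate solutions congruent to $(1,\ldots,1)$ modulo the maximal ideal. With the exponents fixed, this is a first order sentence about valued fields. The theory of algebraically closed nontrivially valued fields of residue characteristic zero is complete~\cite{Robinson}. So the sentence holds in an ultrapower of $\C$, valued by its ring of bounded elements. Hence some complex system of the same shape has $m$ nondegenerate solutions in any prescribed neighborhood of $(1,\ldots,1)$. Take logarithms of the variables and separate real and imaginary parts. Theorem~\ref{Kh}, with $i\leq q-2$ and $q\geq3$, gives
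\[
 m\leq(2L)^{2i}(4iL+q+1)^{2q}\,2^{2q^2}\leq(5qL)^{4q-4}\,2^{2q^2}\leq\beta(L).\qedhere
\]
\end{proof}

Set $L_0=1$ and $L_i=nL_{i-1}\beta(L_{i-1})$. In case (a) we have $ndL_i\leq(ndL_{i-1})^{n+1}$, and in case (b) we have $8^qL_i\leq(8^qL_{i-1})^{4q}$. So $L_n\leq N$ for the corresponding admissible $N$. Let $S_i$ be the set of iterated Jacobians of length at most $L_i$ that involve at most $i!$ of the generators. Then $S_0$ contains the $x_j$ and the $f_j$, and
\[
 S_0\subseteq S_1\subseteq\cdots\subseteq S_n\subseteq G_N.
\]

A \emph{cylinder} is an $S_i$-box $C\subseteq P_i$, with $i\geq1$, that has coordinates
\[
 z_j=t^{-c_j}(g_j-g_j(p)),\qquad g_1,\ldots,g_{i-1}\in S_{i-1},\quad g_i=x_i.
\]
Its \emph{base} is its image $\O[[z_1,\ldots,z_{i-1}]]$ in $P_{i-1}$. The next lemma is the central step. Narrowing a cylinder in the $x_i$ direction need not be a cut by $x_i$, because of \eqref{depth}. But the narrowings we need turn out to be cuts by other iterated Jacobians.

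\begin{lem}\label{narrow}
Let $C\subseteq P_i$ be a cylinder with base $B$, and let $h\in S_{i-1}$ be nonzero in $P_{i-1}$. There is a cylinder $C'\supseteq C$ with base $B$ such that $w_{C'}(h)=w_B(h)$.
\end{lem}
\begin{proof}
Write $z=(z_1,\ldots,z_{i-1})$ and $s=z_i$, and use bars for images modulo $\mm$. Expand
\[
 H=t^{-w_C(h)}h=\sum_{l\geq0}H_l(z)s^l,
\]
and let $m$ be least with $\bar H_m\neq0$. If $m=0$, take $C'=C$. Otherwise put
\[
 \delta=\min_{l<m}\frac{w_B(H_l)}{m-l},\qquad C_1=\O[[z,t^{-\delta}s]].
\]
The number $\delta$ is positive, and it is finite because $H_0\neq0$. We have $w_{C_1}(H)=m\delta$, and this value is attained by a term with $l<m$. So replacing $C$ by $C_1$ lowers $m$. By induction on $m$, it is enough to show that $C_1$ is a cut of $C$ by an element of $S_i$.

Let $\mu$ be the order of $\bar H_m$. Choose a multi-index $\alpha$ with $|\alpha|=\mu$ and $\partial_z^\alpha\bar H_m(0)\neq0$. On the box with coordinates $z$ and $s'=t^{-\delta/2}s$, the reduction of $h$ is $\bar H_m(z)s'^m$. Lemma~\ref{order} gives $m+\mu\leq\beta(L_{i-1})$. For $j\leq i$, define
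\[
 \xi_j(\phi)=[g_1,\ldots,g_{j-1},\phi,g_{j+1},\ldots,g_i,x_{i+1},\ldots,x_n],
\]
and let
\[
 g=\xi_1^{\alpha_1}\cdots\xi_{i-1}^{\alpha_{i-1}}\xi_i^{m-1}(h).
\]
There are fewer than $\beta(L_{i-1})$ operators here, and each adds at most $nL_{i-1}$ to the length. The generators involved are those in $g_1,\ldots,g_{i-1},h$, so there are at most $i!$ of them. Thus $g\in S_i$.

By the chain rule and Lemma~\ref{coords}(2), there is a unit $\eta\in C$ such that $\xi_j$ acts on $P_i$ as a power of $t$ times $D_j=\eta\,\partial/\partial z_j$. So $g$ is a power of $t$ times
\[
 G=D_1^{\alpha_1}\cdots D_{i-1}^{\alpha_{i-1}}D_i^{m-1}H.
\]
Let $\qq=(s,t^\delta)\subseteq C$. The choice of $\delta$ gives $H\in\qq^m$. The derivation $D_i$ maps $\qq^l$ into $\qq^{l-1}$, and the other $D_j$ preserve $\qq$. Hence
\[
 G=su+t^\delta b\qquad\text{with }u,b\in C.
\]
Since $\bar H\equiv\bar H_ms^m$ modulo $s^{m+1}$ and $\bar H_m$ has order $|\alpha|$, the coefficient of $s$ in $\bar G$ at $z=0$ is
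\[
 m!\,\bar\eta(0)^{m-1+\mu}\,\partial_z^\alpha\bar H_m(0)\neq0.
\]
So $u$ is a unit. Therefore $w_C(G)=0$, the polynomial $g$ is a parameter with $z_g=G-G(p)$, and $z,z_g$ is a coordinate system for $C$. Moreover $v(g(p))-w_C(g)=v(G(p))\geq\delta$, so we may cut by $g$ with depth $\delta$. Finally,
\[
 t^{-\delta}z_g=(t^{-\delta}s)\,u+b-b(p)
\]
lies in $C_1$, and its derivative with respect to $t^{-\delta}s$ at $p$ is a unit. So $z,t^{-\delta}z_g$ is a coordinate system for $C_1$. That is, the cut is $C_1$.
\end{proof}

Define
\[
 A_f(p)=\max\Big\{\sum_jv(g_j(p))-v([g_1,\ldots,g_n](p))\Big\}\in\Q\cup\{\infty\},
\]
where the maximum is over $g_1,\ldots,g_n\in G_N$ with $[g_1,\ldots,g_n](p)\neq0$.

\begin{thm}\label{box}
Let $N$ be admissible. There are a $G_N$-box $B\subseteq P_n$ and parameters $g_1,\ldots,g_n\in G_N$, with Jacobian $\Delta=[g_1,\ldots,g_n]$, such that:
\begin{itemize}
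 \item[(1)] $z_{g_1},\ldots,z_{g_n}$ is a coordinate system for $B$.
 \item[(2)] $\Delta/\Delta(p)$, all $x_j/p_j$ and all $f_j/f_j(p)$ are units of $B$.
 \item[(3)] $a(B)\leq A_f(p)$.
\end{itemize}
\end{thm}
\begin{proof}
We show by induction on $i$ that some $S_i$-box $B\subseteq P_i$ has $w_B(f_j)=v(f_j(p))$ for all $j$. For $i=0$, take $B=\O$. Suppose that $B_0\subseteq\cdots\subseteq B_b$ is a sequence of cuts by elements of $S_{i-1}$, leading from the initial box of $P_{i-1}$ to such a box.

We claim that every $B_l$ is the base of a cylinder. For $B_0$, take the initial box of $P_i$. Let $C$ be a cylinder with base $B_l$, and let $B_{l+1}$ be the cut of $B_l$ by $h$ with depth $\delta$. By Lemma~\ref{narrow}, we may assume $w_C(h)=w_{B_l}(h)$. Then the reduction of $h$ on $C$ restricts to its reduction on $B_l$. So $h$ is a parameter on $C$, and $z_h$ can replace one of the first $i-1$ coordinates. Condition \eqref{depth} is the same for $C$ and $B_l$. The cut of $C$ by $h$ with depth $\delta$ is therefore a cylinder with base $B_{l+1}$. This proves the claim.

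Now apply Lemma~\ref{narrow} to a cylinder with base $B_b$, taking $h=f_1,\ldots,f_r$ in turn. By \eqref{mono}, each step preserves the equalities already obtained. This completes the induction.

For $i=n$, take the $g_j$ from Lemma~\ref{coords}(1). By Lemma~\ref{coords}(2), $\Delta$ is a unit of $B$ times $t^{\sum w_B(g_j)-a(B)}$. With \eqref{mono}, this gives (3). The functions in (2) lie in $B$ and have constant term $1$, so they are units.
\end{proof}

We return to the ideal $I=(f_1,\ldots,f_r)\subseteq R$.

\begin{main}
Let $N$ be admissible and let $\jj=\jj_N$. For every $\lambda$ and all sufficiently small rational $\eps>0$,
\[
 \J(I^\lambda)=R\cap\overline{\jj\,I^{\lambda+\eps}}
 =\bigcap_{\nu\in V(\jj)}\{h\in R\mid\nu(h)>\lambda\nu(I)+\nu(\jj)\}.
\]
\end{main}
\begin{proof}
We have $\jj\supseteq R$ because $(x_1\cdots x_n)^{-1}\in\jj$. Let $h\in\J(I^\lambda)$ and let $\nu(I)>0$. By Lemma~\ref{easy}, we need only show that $\nu(h)-\nu(\jj)>\lambda\nu(I)$.

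Completing at $\nu$ embeds $R$ in some $\kappa[[t]]$, over $\C$, so that $v$ restricts to $\nu$. Let $p$ be the image of $(x_1,\ldots,x_n)$. Then $v(g(p))=\nu(g)$ for all $g\in R$, so $A_f(p)=-\nu(\jj)$. Let $B$ be given by Theorem~\ref{box}. The inclusion $R\subseteq P_n$ lands in $B$, because $p\in\O^n$. The derivations $\partial/\partial z_j$ do not decrease $w_B$ on $B$, hence on its fraction field. Also $w_B(I)=\nu(I)>0$. Now \eqref{mono} and Lemma~\ref{change} give
\[
 \nu(h)-\nu(\jj)\geq w_B(h)+a(B)>\lambda w_B(I)=\lambda\nu(I).\qedhere
\]
\end{proof}

Say that $\nu$ \emph{computes a jumping number} of $I$ if, for some nonzero $h\in R$, it minimizes $(\nu(h)+A(\nu))/\nu(I)$ among the valuations with $\nu(I)>0$. The following is a substitute, in every dimension, for Varchenko's adapted coordinates in the plane~\cite{Varchenko}.

\begin{cor}\label{adapted}
Let $N$ be admissible. If $\nu$ computes a jumping number of $I$, then $\nu$ is monomial in some $g_1,\ldots,g_n\in G_N$, and
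\[
 A(\nu)=\nu(g_1)+\cdots+\nu(g_n)-\nu([g_1,\ldots,g_n]).
\]
\end{cor}
\begin{proof}
Let $c$ be the minimum. Then $h\in\J(I^\lambda)$ for all $\lambda<c$. The Main Theorem gives $\nu(h)-\nu(\jj_N)\geq c\,\nu(I)=\nu(h)+A(\nu)$. So equality holds in Lemma~\ref{logpole} for some generator of $\jj_N$.
\end{proof}

\begin{ex}
Let $I=(y^2-xz,\,x^3-yz,\,z^2-x^2y)$ define the curve $(t^3,t^4,t^5)$. Besides a symbolic power and a monomial ideal, Thompson's formula~\cite{Thompson} has one further condition, $\nu(h)\geq\lfloor9\lambda-12\rfloor$. His valuation $\nu$ is monomial in $x$, $y$ and $f_1=y^2-xz$ with weights $3,4,9$, and $\nu(I)=9$. The logarithmic Jacobian $[x,y,f_1]/(xyf_1)=-1/(yf_1)$ has value $-13$. So his condition is $\nu(h)>\lambda\nu(I)+\nu(\jj_N)$.
\end{ex}

\section{The formula for ideals with few terms}

For a monomial ideal or a nondegenerate polynomial, the log canonical threshold solves a linear program. So it is a piecewise rational function of the exponents. We now remove the nondegeneracy. Write $\lct_0(I)$ for the supremum of the $\lambda$ such that $\J(I^\lambda)$ is trivial at the origin.

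\begin{thm}\label{few}
For each $n$ and $k$ there is a finite set $\Phi$ of rational functions over $\Q$ in $nk$ variables with the following property. Let $f_1,\ldots,f_r\in R$ be nonzero, vanish at the origin, and have $k$ terms $c_1x^{\mathbf u_1},\ldots,c_kx^{\mathbf u_k}$ in all. Then
\[
 \lct_0(f_1,\ldots,f_r)=\varphi(\mathbf u_1,\ldots,\mathbf u_k)\quad\text{for some }\varphi\in\Phi.
\]
\end{thm}

Take $\kappa=\C$ and fix $N$ as in case (b). We consider pairs $(\tilde f,p)$, where $\tilde f$ is obtained from $f$ by replacing each $c_l$ by some $\tilde c_l\in c_l+\mm$, the coordinates of $p$ are nonzero elements of $\mm$, and all $\tilde f_j(p)\neq0$. Letting the coefficients move in this way is what removes the size of the exponents from the problem.

\begin{lem}\label{move}
$\lct_0(I)$ is the infimum of $A_{\tilde f}(p)/\min_jv(\tilde f_j(p))$ over all these pairs.
\end{lem}
\begin{proof}
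The threshold is the infimum of $A(\nu)/\nu(I)$ over the $\nu$ centered at the origin. An arc transverse to the divisor of $\nu$ at a general point gives $p$ with $v(g(p))=\nu(g)$ for any prescribed finite set of polynomials $g$. For such $p$, Lemma~\ref{logpole} gives $A_f(p)\leq A(\nu)$. So the infimum in the lemma is at most $\lct_0(I)$.

Conversely, take a pair, the box $B$ given by Theorem~\ref{box}, and $0<\lambda<\lct_0(I)$. Let $\tau=t^{1/e}$, with $e$ so divisible that all the data are defined over $\C((\tau))$. Truncate the $\tilde c_l$ to polynomials in $\tau$ without changing any $w_B(\tilde f_j)$. The truncated polynomials generate an ideal $\tilde I\subseteq R[\tau]$ that restricts to $I$ on $\tau=0$. The restriction theorem~\cite[\S9.5.A]{Lazarsfeld} says $\J(I^\lambda)\subseteq\J(\tilde I^\lambda)|_{\tau=0}$. So $\J(\tilde I^\lambda)$ contains some $h$ that is nonzero at the origin, and then $w_B(h)=0$. Apply Lemma~\ref{change} to $R[\tau]\subseteq\C[[\tau,z]]$, with the derivations $\partial/\partial z_j$ and $\tau\,\partial/\partial\tau$. It gives
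\[
 A_{\tilde f}(p)+\tfrac1e\geq a(B)+\tfrac1e>\lambda\min_jv(\tilde f_j(p)).
\]
Let $e\to\infty$ and $\lambda\to\lct_0(I)$.
\end{proof}

We also need a standard fact from tropical geometry. For a closed subset $W\subseteq(\C^*)^M$ and $\gamma\in\Q^M$, let $W_\gamma$ be the set of vectors of leading coefficients of the points of $W(K)$ with order vector $\gamma$.

\begin{lem}\label{trop}
Given $M$ and $D$, there is a finite arrangement of rational linear hyperplanes in $\R^M$ such that, whenever $W$ is cut out by polynomials of degree at most $D$, the set $W_\gamma$ depends only on the relatively open face containing $\gamma$.
\end{lem}
\begin{proof}
The set $W_\gamma$ is the zero set in the torus of the $\gamma$-initial ideal of the equations~\cite[\S3.2]{MS}. That ideal is generated by the dehomogenized initial forms of a universal Gr\"obner basis of the ideal of the homogenized equations. Such a basis exists in degrees bounded in terms of $M$ and $D$~\cite{Dube}. Take all hyperplanes on which two distinct monomials of at most that degree have equal weight.
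\end{proof}

\begin{proof}[Proof of Theorem~\ref{few}]
There are finitely many ways to distribute $k$ terms among the generators, so we fix one. Let $\mathcal T$ be the finite set of bracket expressions of length at most $nN+1$. Put $y_l=\tilde c_lx^{\mathbf u_l}$, so that $x_j\,\partial y_l/\partial x_j=u_{lj}y_l$. By induction on length, the iterated Jacobian of $\tilde f$ given by $T\in\mathcal T$ is
\[
 x^{\mathbf b_T}Q_T(\mathbf u,y),
\]
where $\mathbf b_T\in\Z^n$ and $Q_T\in\Z[\mathbf u,y]$ depend only on $T$, and $\mathbf b_{[T_1,\ldots,T_n]}=\sum\mathbf b_{T_j}-(1,\ldots,1)$.

Given a pair $(\tilde f,p)$, evaluate $y$ at $p$ and let $Z$ be the set of $T$ with $Q_T(\mathbf u,y)=0$. The set $Z$ determines whether $A_{\tilde f}(p)$ is finite, and we discard the pairs for which it is not. Let $\mathbf m$ be the order vector of $p$. Let $\gamma$ have the entries $\gamma_l=v(y_l)$ and $\gamma_T=v(Q_T(\mathbf u,y))$ for $T\notin Z$. The ratio in Lemma~\ref{move} is
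\begin{equation}\label{ratio}
 \frac{m_1+\cdots+m_n+\max(\gamma_{T_1}+\cdots+\gamma_{T_n}-\gamma_{[T_1,\ldots,T_n]})}{\min_j\gamma_{f_j}},
\end{equation}
with the maximum over $T_j$ of length at most $N$ such that $[T_1,\ldots,T_n]\notin Z$.

In the torus with coordinates $y_l$ and $Y_T$ for $T\notin Z$, let $W$ be defined by $Q_T(\mathbf u,y)=0$ for $T\in Z$ and $Q_T(\mathbf u,y)=Y_T$ for $T\notin Z$. The exponents $\mathbf u$ enter only the coefficients of these equations. So Lemma~\ref{trop} gives an arrangement independent of $\mathbf u$ and $c$. Refine it so that the numerator and denominator of \eqref{ratio} are linear on each face $\sigma$, and consider the cones
\[
 \Gamma_{Z,\sigma}=\{(\mathbf m,\gamma)\mid\mathbf m\in\R_{>0}^n,\ \gamma\in\sigma,\ \gamma_l=\langle\mathbf u_l,\mathbf m\rangle\text{ for }l\leq k\}.
\]

Suppose one point of $\Gamma_{Z,\sigma}$ comes from a pair $(\tilde f,p)$. We claim that every rational point $(\mathbf m',\gamma')$ of the cone does. Let $\theta$ be the vector of leading coefficients of $p$. By Lemma~\ref{trop}, $W(K)$ has a point with order vector $\gamma'$ whose coordinates $y_l'$ have leading coefficients $c_l\theta^{\mathbf u_l}$. Set $p_j'=\theta_jt^{m_j'}$ and $\tilde c_l'=y_l'/(p')^{\mathbf u_l}$. Then $\tilde c_l'\in c_l+\mm$, which proves the claim.

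By Lemma~\ref{move}, $\lct_0(I)$ is therefore the infimum of \eqref{ratio} on one of these finitely many cones. The closure of that cone lies in the nonnegative orthant, and both linear forms in \eqref{ratio} are nonnegative on it. So the infimum is attained on an extremal ray of the closure on which the denominator is positive. This ray is cut out by linear equations from a fixed finite list, with coefficients in $\Z[\mathbf u]$. By Cramer's rule, it is spanned up to sign by one of finitely many vectors with entries in $\Z[\mathbf u]$. Substituting these vectors in the two linear forms gives $\Phi$.
\end{proof}

\section{The formula over the real numbers}

Theorem~\ref{box} does not need $\kappa$ to be algebraically closed, and it allows the coefficients to depend on $t$. These two features give uniform estimates over $\R$. For a real polynomial $f$ of degree at most $d$, take $N=(nd)^{(n+1)^n}$ and put
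\[
 \rho_f(x)=\min\left|\frac{g_1(x)\cdots g_n(x)}{[g_1,\ldots,g_n](x)}\right|,
\]
where the minimum is over $g_1,\ldots,g_n\in G_N$ whose Jacobian is nonzero at $x$. Note that $\rho_f(x)\leq|x_1\cdots x_n|$.

\begin{thm}\label{real}
There is a constant $C$, depending only on $n$ and $d$, such that the following hold for every real polynomial $f$ of degree at most $d$.
\begin{itemize}
 \item[(1)] For $0<\sigma\leq1$, the set $\{x\in[-1,1]^n\mid\rho_f(x)\leq\sigma\}$ has volume at most $C\sigma\log^n(2/\sigma)$.
 \item[(2)] If $p\in\R^n$ and $f(p)\neq0$, then
 \[
  U_p=\{x\mid |f(x)|\leq2|f(p)|\text{ and }|x_j|\leq2|p_j|\text{ for all }j\}
 \]
 has volume at least $\rho_f(p)/C$.
\end{itemize}
In particular, if the supremum $\sigma$ of $\rho_f$ on $\{x\in[-1,1]^n\mid0<|f(x)|\leq\eps\}$ is positive, then
\begin{align*}
 \vol\{x\in[-1,1]^n\mid|f(x)|\leq\eps\}&\leq C\sigma\log^n(2/\sigma),\\
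 \vol\{x\in[-2,2]^n\mid|f(x)|\leq2\eps\}&\geq\sigma/C.
\end{align*}
\end{thm}
\begin{proof}
For (1), it is enough to treat one tuple $g=(g_1,\ldots,g_n)$ with Jacobian $\Delta\not\equiv0$, and to bound the volume of the part of the cube where $|g_1\cdots g_n|\leq\sigma|\Delta|$. The $g_j$ have degree at most $D=dN$, and we may scale each to have sup norm $1$ on the cube. The inequality of Brudnyi and Ganzburg~\cite{BG} says that the part of the cube where $|g_j|\leq\delta$ has volume at most $4n2^n\delta^{1/D}$. Take $\delta=(\sigma/2)^D$ and remove these $n$ sets. The map $g$ has at most $D^n$ nondegenerate preimages of any point. So, changing variables as in~\cite{Gressman}, what remains has volume at most
\[
 \sigma\int_{\text{all }\delta\leq|g_j|\leq1}\frac{|\Delta|\,dx}{|g_1\cdots g_n|}\leq\sigma D^n\big(2\log(1/\delta)\big)^n.
\]

For (2), we may assume that all $p_j\neq0$, since otherwise $\rho_f(p)=0$. Consider the following first order statement about ordered fields.
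\begin{quote}
There is $\eta>0$ such that, for all $f$ of degree at most $d$ and all $p$ with $p_1\cdots p_nf(p)\neq0$, some $g_1,\ldots,g_n\in G_N$ with $\Delta(p)\neq0$ have this property: whenever $|y_j-g_j(p)|\leq\eta|g_j(p)|$ for all $j$, there is $x\in U_p$ with $g(x)=y$ and $|\Delta(x)|\leq2|\Delta(p)|$.
\end{quote}
It holds with $\eta=t$ in the real closed field $K$ obtained from $\kappa=\R$. Indeed, take $B$ and $g$ from Theorem~\ref{box}. By \eqref{mono}, the numbers $t^{-w_B(g_j)}(y_j-g_j(p))$ lie in $\mm$. Substituting them for the coordinates $z_{g_j}$ gives a point $x\in K^n$ with $g(x)=y$. By Theorem~\ref{box}(2), the ratios $x_j/p_j$, $f(x)/f(p)$ and $\Delta(x)/\Delta(p)$ lie in $1+\mm$.

By Tarski's transfer principle, the statement holds over $\R$. Changing variables then gives
\[
 2|\Delta(p)|\vol(U_p)\geq(2\eta)^n|g_1(p)\cdots g_n(p)|,
\]
which proves (2). The two displayed estimates follow from (1) and (2).
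\end{proof}

\begin{cor}
Let $f\neq0$ and $f(0)=0$. The supremum of the $c\geq0$ for which $|f|^{-c}$ is integrable near $0\in\R^n$ equals the supremum of the $c\geq0$ for which $\rho_f/|f|^c$ is bounded on $\{f\neq0\}$ near $0$.
\end{cor}
\begin{proof}
If $|f|^{-c}$ is integrable, integrate it over $U_p$ and apply Theorem~\ref{real}(2) to bound $\rho_f(p)/|f(p)|^c$. If this ratio is bounded, Theorem~\ref{real}(1) shows that the set where $|f|\leq\eps$ near $0$ has volume $O(\eps^c\log^n(1/\eps))$. So $|f|^{-c'}$ is integrable for all $c'<c$.
\end{proof}

\end{document}
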